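\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,times}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{set}[thm]{Setting}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newenvironment{pf}{\par\smallskip\noindent\emph{Proof.}}{\hfill$\square$\par\medskip}
\newenvironment{pf*}[1]{\par\smallskip\noindent\emph{#1.}}{\hfill$\square$\par\medskip}
\def\Br{{\rm Br}}
\def\cd{{\rm cd}}
\def\ch{{\rm ch}}
\def\Nrd{{\rm Nrd}}
\def\dlog{d{\rm log}}
\def\bQ{\mathbb Q}
\def\fm{\mathfrak m}
\def\fp{\mathfrak p}
\def\lra{\longrightarrow}
\def\ol#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}

\begin{document}
\title{On Serre's Conjecture II for discretely valued fields\\ with imperfect residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}
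\maketitle

\section{Introduction}\label{sect1}

Let $K$ be a field which is complete for a discrete valuation, and let $k$ be the residue field. Let $G$ be a semisimple simply connected group over $K$. When $K$ is a $p$-adic field, a theorem of Kneser asserts that
\begin{equation}\label{eq1}
H^1(K,G)=1 .
\end{equation}
In their paper \cite{BT}, Bruhat and Tits proved \eqref{eq1} whenever $k$ is {\it perfect} of cohomological dimension at most one. They also showed that an anisotropic absolutely almost simple group over such a field $K$ is of type $A$.

The vanishing \eqref{eq1} is a case of Serre's Conjecture II, which predicts it for every field of dimension at most two. For a field $F$ of characteristic zero, this hypothesis means $\cd(F)\le 2$. In characteristic $p$ one requires in addition that $[F:F^p]\le p^2$ and that Kato's group $H^3_p(F')$ vanish for every finite extension $F'/F$, cf.\ \cite{Se2}. The hypothesis does not force the residue field of $K$ to be perfect. For example, it holds for the fraction field of a Cohen ring of the separable closure of $\mathbb F_p(t)$. Serre asked in \cite{Se2} \S5.1 whether the theorem of Bruhat and Tits extends to imperfect residue fields. The question is recorded as open in Gille's survey \cite{G2}, and we know of no later solution. The purpose of this note is to answer it.

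Following Kato, we say that $k$ has {\it dimension at most one} if its finite extensions have trivial Brauer group and, in characteristic $p>0$, if $[k:k^p]\le p$ (cf.\ Definition \ref{def1}). Our main result has no restriction on the characteristics or on the type of the group:

\begin{thm}[Theorems \ref{thm4-1} and \ref{thm4-2}]\label{thm1}
Let $K$ be a henselian discrete valuation field with residue field $k$. Then the following two conditions are equivalent.
\begin{enumerate}
\item[{\rm(a)}] $k$ has dimension at most one.
\item[{\rm(b)}] $H^1(K',G)=1$ for every finite extension $K'/K$ and every semisimple simply connected group $G$ over $K'$.
\end{enumerate}
When they hold, every anisotropic absolutely almost simple group over $K$ is of type $A$.
\end{thm}

If $K$ is complete of dimension at most two, then $k$ has dimension at most one, by \cite{Se1} II.4.3 away from the residue characteristic and by Kato \cite{K} at the residue characteristic. Hence we obtain:

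\begin{cor}
Serre's Conjecture {\rm II} holds for every complete discrete valuation field.
\end{cor}

Over general fields, Conjecture II is known for classical groups by Bayer-Fluckiger and Parimala \cite{BP} and, in the imperfect case, by Berhuy, Frings and Tignol \cite{BFT}. For trialitarian $D_4$ and for $E_6$, $E_7$ and $E_8$, the results of Gille \cite{G1}, \cite{G3} and Chernousov \cite{Che} need hypotheses on the Tits algebras or on splitting fields. These four types are therefore the new cases of (a)$\Rightarrow$(b). The method of \cite{BT} starts from the fact that $G$ becomes quasi-split over the maximal unramified extension of $K$. This fails for imperfect $k$, where that extension has non-zero Brauer group.

Our proof instead builds on the results of Gille and Chernousov, mostly in the form given to them by Colliot-Th\'el\`ene, Gille and Parimala \cite{CGP}. It has three ingredients. The first is the equality of period and index. At the residue characteristic, this equality is contained in a theorem of Chipchakov \cite{Chi}. We include a short proof in \S\ref{sect2}, by successive approximation along the unit filtration of Bloch and Kato. The second ingredient, needed for $E_8$, is a tower of cyclic extensions of degrees $2$, $3$ and $5$ which lowers the cohomological dimension at these primes, cf.\ \S\ref{sect3}. These two settle the case $\ch(K)=0$.

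The third ingredient is a passage from mixed characteristic to $k((t))$, cf.\ Lemma \ref{lem4}. Izquierdo and Lucchini Arteche \cite{IL} showed that Conjecture II for all fields of characteristic zero implies it in positive characteristic. Here we may use only discretely valued fields. We approximate $k((t))$ by highly ramified fields of characteristic zero, following the idea of Krasner and Deligne \cite{D}, and pass to the limit by coarsening the valuation of an ultraproduct, a device used for instance by Jahnke and Kartas \cite{JK}. Rational points of torsors survive this limit by a theorem of Guo \cite{Gu}.

\bigskip
We fix the following terminology and notation. We write $\Br(F)$ for the Brauer group of a field $F$.

\begin{defn}\label{def1}
{\rm For a field $k$ of characteristic $p\ge 0$, we write $\dim(k)\le 1$ if the following conditions hold.
\begin{enumerate}
\item[(1)] $\Br(k')=0$ for every finite extension $k'/k$.
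\item[(2)] If $p>0$, then $[k:k^p]\le p$.
\end{enumerate}
Both conditions pass to algebraic extensions of $k$.}
\end{defn}

\begin{set}\label{set1}
$K$ is a complete discrete valuation field with valuation ring $O_K$, maximal ideal $\fm$, normalized valuation $v$ and prime element $\pi$. The residue field $k$ has characteristic $p\ge0$ and satisfies $\dim(k)\le 1$. The residue class of $x\in O_K$ is denoted by $\ol x$.
\end{set}
Every finite extension of $K$ is again as in Setting \ref{set1}.

\section{Structure of the group $K_2(K)/p$}\label{sect2}

Let $K$ be as in Setting \ref{set1}. In this section we assume that $\ch(K)=0$, that $p>0$, and that $K$ contains a primitive $p$-th root of unity. Put $e':=p\,v(p)/(p-1)$, which is an integer.

\begin{defn}
{\rm\begin{enumerate}
\item[(1)] For $m\ge1$, let $U^m\subset K_2(K)/p$ be the subgroup generated by the symbols $\{u,b\}$ with $u\in 1+\fm^m$ and $b\in K^\times$.
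\item[(2)] Put $\omega:=\Omega^1_k\oplus k\cdot\dlog(\pi)$, where $\dlog(\pi)$ is a formal generator. For $b=\pi^r u$ with $u\in O_K^\times$, put
\[ \dlog(b):=d\ol u/\ol u+r\cdot\dlog(\pi)\in\omega . \]
\end{enumerate}}
\end{defn}
Since $[k:k^p]\le p$, we have $\dim_k\Omega^1_k\le 1$ and $\dim_k\omega\le2$. The following facts are due to Kato \cite{K} and Bloch--Kato \cite{BK} \S\S2, 4, 5. They hold for an arbitrary residue field of characteristic $p$.

\begin{fact}\label{fact2}
\begin{enumerate}
\item[{\rm(1)}] We have $\{1+\fm^i,1+\fm^j\}\subset U^{i+j}$ for $i,j\ge1$, and $U^m=0$ for $m>e'$.
\item[{\rm(2)}] The quotient of $K_2(K)/p$ by $U^1$ is isomorphic to $K_2(k)/p\oplus k^\times/p$, where $\ol t\in k^\times$ corresponds to $\{t,\pi\}$. The group $K_2(k)/p$ embeds into $\Omega^2_k$.
\item[{\rm(3)}] For $m\ge1$ there is a surjective homomorphism
\[ \rho_m:\omega\lra U^m/U^{m+1},\qquad \ol x\cdot\dlog(b)\mapsto\{1+\pi^mx,b\}\quad(x\in O_K,\ b\in K^\times). \]
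\item[{\rm(4)}] If $m<e'$ and $p\nmid m$, then $\rho_m$ is bijective on $\Omega^1_k$. If $m<e'$ and $p\,|\,m$, then its kernel is $Z^1_k\oplus k^p\cdot\dlog(\pi)$, where $Z^1_k$ denotes the closed forms. The group $\rho_{e'}(\Omega^1_k)$ is isomorphic to the $p$-torsion part of $\Br(k)$.
\end{enumerate}
\end{fact}

\begin{thm}\label{thm2}
Every element of $K_2(K)/p$ is a single symbol.
\end{thm}
The proof uses the following standard congruence.

\begin{lem}\label{lem2}
Let $i,j\ge1$, $0\ne a\in\fm^i$ and $c\in\fm^j$. Then
\[ \{1-a,1-c\}\equiv\{1-ac,a\} \mod U^{i+j+1}. \]
\end{lem}
\begin{pf}
We may assume $c\neq0$. Put $w:=1-ac$ and $z:=(1-a)/w$, so that $1-z=a(1-c)/w$. Expanding $\{z,1-z\}=0$ and using $\{1-a,a\}=0$, we get
\[ \{1-a,1-c\}=\{w,a\}+\{1-a,w\}+\{w,1-c\}-\{w,w\}. \]
The last three terms lie in $U^{i+j+1}$ by Fact \ref{fact2}\,(1).
\end{pf}

\begin{pf*}{Proof of Theorem \ref{thm2}}
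Let $\alpha\in K_2(K)/p$ be non-zero. Since $U^r=0$ for $r>e'$, it suffices to find, for each $r$, a symbol congruent to $\alpha$ modulo $U^r$.

We first treat the case $\alpha\notin U^1$. As $\Omega^2_k=0$, Fact \ref{fact2}\,(2) gives $\alpha\equiv\{a,b\}$ modulo $U^1$, where $a$ is a unit with $\ol a\notin k^p$ and $b$ is a prime element. Suppose that such a congruence holds modulo $U^r$ for some $r\ge1$. The elements $\dlog(a)$ and $\dlog(b)$ form a basis of $\omega$. By Fact \ref{fact2}\,(3), there are $u,u'\in1+\fm^r$ with
\begin{equation}\label{eq2-1}
\alpha\equiv\{a,b\}+\{u,b\}+\{u',a\}\mod U^{r+1}.
\end{equation}
Since $\{u,u'\}\in U^{2r}$, the right hand side is congruent to $\{au,b/u'\}$. The pair $(au,b/u')$ has the same properties as $(a,b)$, and we conclude by induction on $r$.

Next suppose $\alpha\in U^{e'}$. Since $\Br(k)=0$, Fact \ref{fact2} shows that $\alpha=\{1+\pi^{e'}x,\pi\}$ for some $x\in O_K$.

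It remains to treat $\alpha\in U^m\smallsetminus U^{m+1}$ with $1\le m<e'$. We prove the following assertion by induction on $r\ge m+1$:
\begin{enumerate}
\item[$(*)_r$] {\it There are $a,b\in K^\times$ such that $v(a)=m$, the elements $\dlog(a)$ and $\dlog(b)$ form a basis of $\omega$, and $\alpha\equiv\{1-a,b\}$ modulo $U^r$.}
\end{enumerate}
Let $r=m+1$. If $p\nmid m$, then the class of $\alpha$ is $\rho_m(\ol x\cdot\dlog(b))$ for units $x$ and $b$ with $\ol b\notin k^p$, because $\dim_k\Omega^1_k\le1$. Put $a:=-\pi^mx$. The coefficient of $\dlog(\pi)$ in $\dlog(a)$ is $m\neq0$, while $\dlog(b)$ is a non-zero element of $\Omega^1_k$. Hence these two elements form a basis. If $p\,|\,m$, then $Z^1_k=\Omega^1_k$ shows that the class of $\alpha$ is $\rho_m(\ol x\cdot\dlog(\pi))$ with $\ol x\notin k^p$. Put $a:=-\pi^mx$ and $b:=\pi$. Then $\dlog(a)=d\ol x/\ol x$ is a non-zero element of $\Omega^1_k$, and we again have a basis. This proves $(*)_{m+1}$.

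Assume $(*)_r$. As in \eqref{eq2-1}, there are $u,u'\in1+\fm^r$ with
\[ \alpha\equiv\{1-a,b\}+\{u,b\}+\{u',a\}\mod U^{r+1}. \]
Write $u'=1-ac$ with $c\in\fm^{r-m}$. By Lemma \ref{lem2} and Fact \ref{fact2}\,(1), we have
\begin{align*}
\{(1-a)u,\,b(1-c)\}&=\{1-a,b\}+\{u,b\}+\{1-a,1-c\}+\{u,1-c\}\\
&\equiv\alpha\mod U^{r+1}.
\end{align*}
Put $a':=1-(1-a)u$ and $b':=b(1-c)$. Since $r>m$, both $a'/a$ and $b'/b$ lie in $1+\fm$. Hence $v(a')=m$, $\dlog(a')=\dlog(a)$ and $\dlog(b')=\dlog(b)$. This gives $(*)_{r+1}$ and proves the theorem.
\end{pf*}

\section{Brauer groups and cohomological dimension}\label{sect3}

Let $K$ be as in Setting \ref{set1}, and assume $\ch(K)=0$. We call a finite extension {\it elementary} if it is a tower of cyclic extensions of degree $2$, $3$ or $5$.

\begin{thm}\label{thm3}
\begin{enumerate}
\item[{\rm(1)}] We have $\cd(K)\le2$.
\item[{\rm(2)}] Period and index agree for every central simple algebra over a finite extension of $K$.
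\item[{\rm(3)}] There is an increasing union $L$ of elementary extensions of $K$ such that $\cd_\ell(L)\le1$ for $\ell=2,3,5$.
\end{enumerate}
\end{thm}
We begin with a consequence of Witt's description of the Brauer group.

\begin{lem}\label{lem3}
Let $F$ be a henselian discrete valuation field of characteristic $0$ whose residue field $\kappa$ satisfies $\dim(\kappa)\le1$. Let $\alpha\in\Br(F)$ have order $n$, and assume that $\kappa$ is perfect or that $n$ is invertible in $\kappa$. Then $\alpha$ has index $n$, and it is split by every finite extension of $F$ whose ramification index is divisible by $n$.
\end{lem}
\begin{pf}
Under either assumption, $\alpha$ is split by an unramified extension. Since $\Br(\kappa)=0$, Witt's theorem shows that $\alpha$ is the cyclic class $(\chi,\varpi)$, where $\varpi$ is a prime element and $\chi$ is an unramified character of order $n$. So $\alpha$ has index $n$. Let $F'/F$ have ramification index divisible by $n$, and write $\varpi=uy^n$ with a unit $u$ of $F'$. Then $\alpha_{F'}=(\chi,u)$ comes from the Brauer group of the residue field of $F'$, which is zero.
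\end{pf}

\begin{pf*}{Proof of Theorem \ref{thm3}}
(1) For $\ell\ne p$ we have $\cd_\ell(K)\le\cd_\ell(k)+1\le2$ by \cite{Se1} II.4.3. For $\ell=p$, Kato \cite{K} proved that $\cd_p(K)\le2$ if and only if $[k:k^p]\le p$ and $\Br(k')$ has no $p$-torsion for every finite extension $k'/k$.

(2) By primary decomposition and Lemma \ref{lem3}, we need only consider classes of $p$-power order, with $p>0$. Let $K'/K$ be finite and let $\alpha\in\Br(K')$ have order $p$. Over $K'(\mu_p)$, the class $\alpha$ lies in the image of $K_2/p$ by the Merkurjev--Suslin theorem. By Theorem \ref{thm2}, it is there the class of a symbol algebra of degree $p$. As $[K'(\mu_p):K']$ is prime to $p$, the index of $\alpha$ is $p$.

If $\alpha$ has order $p^r$, then $p^{r-1}\alpha$ is thus split by an extension of degree $p$, over which the order of $\alpha$ divides $p^{r-1}$. The assertion follows by induction on $r$.

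(3) If $k$ is imperfect and $p\in\{2,3,5\}$, choose a unit $t$ with $\ol t\notin k^p$ and a compatible system of $p$-power roots of $t$, and put $K_1:=\bigcup_nK(t^{1/p^n})$. The field $K(t^{1/p^n})$ has degree $p^n$ over $K$ and residue field $k(\ol t^{\,1/p^n})=k^{1/p^n}$. Hence $K_1$ is a henselian discrete valuation field with prime element $\pi$ and perfect residue field. In all other cases put $t:=1$ and $K_1:=K$. In every case, Lemma \ref{lem3} applies to the classes of order $2$, $3$ or $5$ over finite extensions of $K_1$. Now put
\[ L:=\bigcup_{n\ge1}L_n,\qquad L_n:=K\big(\mu_{30^n},\,\pi^{1/30^n},\,t^{1/30^n}\big). \]
The extensions $K(\mu_{30^n})/K$ and $L_n/K(\mu_{30^n})$ are abelian, and their degrees have no prime factors other than $2$, $3$ and $5$. So $L_n/K$ is elementary. Note that $K_1\subset L$.

Let $\ell\in\{2,3,5\}$, let $L'/L$ be finite, and let $\alpha\in\Br(L')$ be killed by $\ell$. Then $\alpha$ comes from a class killed by $\ell$ over a finite extension $F$ of $K_1$ contained in $L'$. For large $n$, the ramification index of $F(\pi^{1/\ell^n})/F$ is divisible by $\ell$. This extension lies in $L'$, so $\alpha=0$ by Lemma \ref{lem3}. It follows that $\cd_\ell(L)\le1$, cf.\ \cite{Se1} II.2.3.
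\end{pf*}

\section{Triviality of torsors}\label{sect4}

The main result of this note is the following.

\begin{thm}\label{thm4-1}
Let $K$ be a henselian discrete valuation field whose residue field $k$ satisfies $\dim(k)\le1$, and let $G$ be a semisimple simply connected group over $K$.
\begin{enumerate}
\item[{\rm(1)}] We have $H^1(K,G)=1$.
\item[{\rm(2)}] If $G$ is absolutely almost simple and not of type $A$, then $G$ is isotropic.
\end{enumerate}
\end{thm}
We prove the theorem here up to Lemma \ref{lem4}, which is the subject of \S\ref{sect5}. We need three results on algebraic groups. Let $E_8$ denote the split group of that type.

\begin{fact}\label{fact4}
Let $F$ be a field of characteristic $0$.
\begin{enumerate}
\item[{\rm(1)}] {\rm(\cite{CGP} Theorems 1.2 and 2.1)} Assume that $\cd(F)\le2$ and that period and index agree over all finite extensions of $F$. Let $G$ be a semisimple simply connected $F$-group without factors of type $E_8$. Then $H^1(F,G)=1$. If $G$ has a factor which is not of type $A$, then $G$ is isotropic.
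\item[{\rm(2)}] {\rm(\cite{G1} Th\'eor\`eme 11)} Assume that $\cd(F)\le2$, and let $F'/F$ be cyclic of degree $2$, $3$ or $5$. Then $H^1(F,E_8)\to H^1(F',E_8)$ has trivial kernel.
\item[{\rm(3)}] {\rm(\cite{Se2} \S4.4)} If $\cd_\ell(F)\le1$ for $\ell=2,3,5$, then $H^1(F,E_8)=1$.
\end{enumerate}
\end{fact}

Both assertions of Theorem \ref{thm4-1} say that a smooth $K$-scheme of finite type has a rational point. For (1) this scheme is a $G$-torsor. For (2) it is the projective scheme $P(G)$ of parabolic subgroups of $G$ other than $G$ itself. Since $K$ is henselian, a smooth $K$-scheme with a point over the completion of $K$ has a $K$-point (\cite{GGM} Proposition 3.5.2). We may therefore assume that $K$ is as in Setting \ref{set1}.

\begin{lem}\label{lem4-0}
Theorem {\rm\ref{thm4-1}} holds when $\ch(K)=0$.
\end{lem}
\begin{pf}
The group $G$ is a product of Weil restrictions of absolutely almost simple simply connected groups over finite extensions of $K$. By Shapiro's lemma, we may assume that $G$ is absolutely almost simple. If $G$ is not of type $E_8$, both assertions follow from Theorem \ref{thm3}\,(1),\,(2) and Fact \ref{fact4}\,(1).

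Let $\xi\in H^1(K,E_8)$, and let $L$ be as in Theorem \ref{thm3}\,(3). By Fact \ref{fact4}\,(3), $\xi$ is trivial over $L$. Hence it is trivial over the top of a finite tower
\[ K=F_0\subset F_1\subset\dotsb\subset F_r \]
of cyclic extensions of degree $2$, $3$ or $5$. Each $F_i$ has cohomological dimension at most two. By Fact \ref{fact4}\,(2) and descending induction on $i$, the class $\xi$ is trivial over every $F_i$. Thus $H^1(K,E_8)=1$. Since $E_8$ is its own automorphism group, every $K$-group of type $E_8$ is split, and both assertions hold for it.
\end{pf}

If $\ch(K)=p>0$, then $K\cong k((t))$ by Cohen's structure theorem. Hence Theorem \ref{thm4-1} follows from Lemma \ref{lem4-0} and the next lemma.

\begin{lem}\label{lem4}
Let $k$ be a field of characteristic $p>0$. Suppose that the assertions {\rm(1)} and {\rm(2)} of Theorem {\rm\ref{thm4-1}} hold for all semisimple simply connected groups over all complete discrete valuation fields of characteristic $0$ with residue field $k$. Then they hold over $k((t))$.
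\end{lem}

Before proving the lemma, we show that the hypothesis on $k$ is necessary.

\begin{thm}\label{thm4-2}
Let $K$ be a henselian discrete valuation field whose residue field $k$ does not satisfy $\dim(k)\le1$. Then there are a finite extension $K'/K$ and a central simple $K'$-algebra $D$ with $H^1(K',{\rm SL}_1(D))\ne1$.
\end{thm}
\begin{pf}
We will find $K'$ and $D$, of degree $n>1$, together with an $O_{K'}$-order $\Lambda\subset D$ such that $\Lambda/\varpi\Lambda$ is a division ring, where $\varpi$ is a prime element of $K'$. This suffices. Indeed, every non-zero element of $D$ is then the product of a power of $\varpi$ and a unit of $\Lambda$, so the valuation of its reduced norm is divisible by $n$. Hence $\varpi$ is non-trivial in $K'^\times/\Nrd(D^\times)=H^1(K',{\rm SL}_1(D))$.

Suppose that $\Br(k')\ne0$ for a finite extension $k'/k$. Choose $K'$ with residue field $k'$. As $O_{K'}$ is henselian, a non-commutative central division algebra over $k'$ lifts to an Azumaya algebra $\Lambda$, which is as required.

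Otherwise we have $\ch(k)=p>0$ and $[k:k^p]\ge p^2$. Put $K':=K(\zeta)$, with a primitive $p$-th root of unity $\zeta$, if $\ch(K)=0$, and put $K':=K$ if $\ch(K)=p$. Choose units $a,b$ of $K'$ whose classes in the residue field $k'$ are $p$-independent. Let $\Lambda$ be the $O_{K'}$-algebra generated by $x$ and $y$ with the relations
\[ \begin{cases}
x^p=a,\quad y^p=b,\quad yx=\zeta xy & (\ch(K)=0),\\
x^p-\varpi^{p-1}x=a,\quad y^p=b,\quad yx=(x+\varpi)y\quad & (\ch(K)=p).
\end{cases} \]
It is an order in a cyclic algebra of degree $p$, and $\Lambda/\varpi\Lambda$ is the field $k'(\ol a^{\,1/p},\ol b^{\,1/p})$.
\end{pf}

\section{Proof of Lemma \ref{lem4}}\label{sect5}

Let $C$ be a Cohen ring of $k$. For $e\ge1$, put
\[ O_e:=C[T]/(T^e-p),\qquad K_e:=O_e[1/p]. \]
Then $K_e$ is a complete discrete valuation field of characteristic $0$ with residue field $k$, and $O_e/pO_e\cong k[t]/(t^e)$. Fix a non-principal ultrafilter on the set of positive integers. We say ``almost all $e$'' for a set of indices belonging to it. Let $O$ and $F$ be the ultraproducts of the $O_e$ and of the $K_e$, respectively, and let $\wt k$ be the ultrapower of $k$. By \L o\'s's theorem, $O$ is a henselian valuation ring with fraction field $F$.

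\begin{sublem}\label{sublem5}
\begin{enumerate}
\item[{\rm(1)}] There is a henselian valuation ring $V$ with fraction field $F$ and residue field $\wt k((t))$.
\item[{\rm(2)}] Let $Z$ be a scheme of finite type over $k((t))$. If $Z$ has a point over $\wt k((t))$, then it has a point over $k((t))$.
\item[{\rm(3)}] The assertions {\rm(1)} and {\rm(2)} of Theorem {\rm\ref{thm4-1}} hold for all semisimple simply connected groups over $F$.
\end{enumerate}
\end{sublem}
\begin{pf*}{Proof of Sublemma \ref{sublem5}}
(1) For each $n$, the maps $O_e\to k[t]/(t^n)$ with $e\ge n$ induce a ring homomorphism $O\to\wt k[t]/(t^n)$. In the limit over $n$ we obtain
\[ \theta:O\lra\wt k[[t]]. \]
This map is surjective. Indeed, let $\sum_ia_it^i$ be given, with $a_i$ represented by the sequence $(a_{i,e})_e$. Choose $x_e\in O_e$ reducing to $\sum_{i<e}a_{i,e}t^i$ modulo $p$. Then $\theta$ sends $(x_e)_e$ to the given series.

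Put $\fp:=\ker(\theta)$ and $V:=O_\fp$. A localization of a henselian valuation ring at a prime ideal is again a henselian valuation ring. The residue field of $V$ is the fraction field of $O/\fp\cong\wt k[[t]]$.

(2) We may assume that $Z$ is affine. After multiplying the coordinates by a power of $t$ and clearing denominators, the given point is a solution in $\wt k[[t]]$ of a finite system of polynomial equations over $k[[t]]$ which defines $Z$.

For each $n$, solving this system modulo $t^n$ amounts to solving finitely many polynomial equations with coefficients in $k$. These have a solution in $\wt k$, hence one in $k$. So the system is solvable in $k[[t]]/(t^n)$ for all $n$. By Greenberg's theorem \cite{Gr}, a finite system over a complete discrete valuation ring which is solvable modulo every power of the maximal ideal has an exact solution. This gives the required point.

(3) Let $G$ be a semisimple simply connected $F$-group. Let $Z$ be a $G$-torsor or, if $G$ is absolutely almost simple and not of type $A$, the scheme $P(G)$. The pair $(G,Z)$ descends to a pair $(G_B,Z_B)$ of the same kind over a finitely generated $\bQ$-subalgebra $B\subset F$. Since $B$ is finitely presented, the inclusion $B\subset F$ is induced by homomorphisms $B\to K_e$ defined for almost all $e$.

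By the hypothesis of Lemma \ref{lem4}, the scheme $Z_B\otimes_BK_e$ has a $K_e$-point for each such $e$. For almost all $e$, these points lie in one and the same member of a finite affine open covering of $Z_B$. Their coordinates define an $F$-point of $Z$.
\end{pf*}

To pass from $F$ to the residue field of $V$, we use the following results.

\begin{fact}\label{fact5}
\begin{enumerate}
\item[{\rm(1)}] {\rm(\cite{SGA3} XXIV, Propositions 1.21 and 8.1)} Let $R$ be a henselian local ring with residue field $\kappa$. Every reductive $\kappa$-group lifts to a reductive group scheme $\mathcal G$ over $R$, and the map $H^1(R,\mathcal G)\to H^1(\kappa,\mathcal G_\kappa)$ is bijective.
\item[{\rm(2)}] {\rm(Guo \cite{Gu})} Let $R$ be a valuation ring of arbitrary rank with fraction field $E$, and let $\mathcal G$ be a reductive group scheme over $R$. Then a $\mathcal G$-torsor which is trivial over $E$ is trivial.
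\end{enumerate}
\end{fact}

\begin{pf*}{Proof of Lemma \ref{lem4}}
Let $G$ be a semisimple simply connected group over $k((t))$, and let $V$ be as in Sublemma \ref{sublem5}\,(1). By Fact \ref{fact5}\,(1), the base change of $G$ to $\wt k((t))$ lifts to a reductive group scheme $\mathcal G$ over $V$. The root datum of the geometric fibers of $\mathcal G$ is constant. Hence $\mathcal G_F$ is semisimple and simply connected, of the same type as $G$.

Let $X$ be a $G$-torsor. Its base change to $\wt k((t))$ lifts to a $\mathcal G$-torsor $\mathcal X$. By Sublemma \ref{sublem5}\,(3), we have $\mathcal X(F)\ne\emptyset$, and so $\mathcal X(V)\neq\emptyset$ by Fact \ref{fact5}\,(2). Reducing a $V$-point, we obtain a point of $X$ over $\wt k((t))$. Then $X$ is trivial by Sublemma \ref{sublem5}\,(2). This proves the assertion (1).

Suppose finally that $G$ is absolutely almost simple and not of type $A$. The scheme $P(\mathcal G)$ is proper over $V$ and has an $F$-point by Sublemma \ref{sublem5}\,(3). Hence it has a $V$-point by the valuative criterion. Thus $P(G)$ has a point over $\wt k((t))$, and one over $k((t))$ by Sublemma \ref{sublem5}\,(2). So $G$ is isotropic. Lemma \ref{lem4} is proved, and with it Theorems \ref{thm4-1} and \ref{thm1}.
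\end{pf*}

\end{document}
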